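\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textnormal{(\alph{enumi})}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\nuc}{\mathrm{nuc}}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mrk}{mrk}
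\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
We compute the radius of comparison of the $C^*$-algebra of a minimal, effective and amenable ample groupoid with Cantor unit space, dynamical comparison and abelian isotropy subgroups. It is half of a new invariant, the mean rank of the isotropy. The nuclear dimension is therefore at most $1$ when the mean rank vanishes, and is infinite otherwise. The isotropy subgroups need not vary continuously and may have infinite rank, and every value of the mean rank occurs. The proof rests on a local-to-global principle for Cuntz comparison which holds with no restriction on the isotropy. We use the same principle to show that every minimal and topologically free action of a countable virtually solvable group on the Cantor set has a classifiable crossed product, whatever its stabilisers. The same holds for amenable wreath products and for products of two infinite amenable groups.
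\end{abstract}

\title[Simple groupoid $C^*$-algebras with large isotropy]{Nuclear dimension of simple groupoid $C^*$-algebras with large isotropy, with applications to actions of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The nuclear dimension of Winter and Zacharias \cite{WZ} separates the simple nuclear $C^*$-algebras that can be classified from those that cannot. A unital, separable, simple and infinite-dimensional $C^*$-algebra which has finite nuclear dimension and satisfies the Universal Coefficient Theorem (UCT) is determined by its Elliott invariant \cite{TWW}; we call such an algebra \emph{classifiable}. The Toms--Winter conjecture has recently been proved \cite{EHSSTW,OA2}. As a result, a unital, separable, simple, infinite-dimensional and nuclear $C^*$-algebra with a trace has nuclear dimension at most $1$ if its radius of comparison is zero, and has infinite nuclear dimension otherwise. For the $C^*$-algebra of a minimal, effective and amenable \'etale groupoid with compact infinite unit space, the other hypotheses of the classification theorem are automatic. The problem is to decide, from the groupoid, which alternative holds.

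\medskip

Isotropy is a basic obstacle. The bounds on nuclear dimension in \cite{GWY,BL} require finite dynamic asymptotic dimension, which forces the isotropy subgroups to be locally finite. An Huef and Williams \cite[Theorem~5.4]{aHW} allow large isotropy subgroups, such as free abelian ones, and obtain a bound which involves the supremum of the dimensions of their duals. They need the isotropy subgroups to vary continuously. In an effective groupoid this means that the isotropy is trivial \cite[Lemma~2.2]{aHW}. So their theorem does not reach any simple $C^*$-algebra of an amenable groupoid with non-trivial isotropy, and it leaves open how large the isotropy may be before the nuclear dimension becomes infinite.

\medskip

The same question is prominent for crossed products. Gardella, Geffen, Gesing, Kopsacheilis and Naryshkin ask for a dynamical characterisation of $\cZ$-stability for amenable, minimal and topologically free actions \cite[Problem~A]{GGGKN}. Glasner and Liu \cite{GL} proved that every action of a countably infinite amenable group on the Cantor set has dynamical comparison. Together with \cite{GGGKN}, this settles the minimal actions on the Cantor set of amenable groups that are essentially free for every invariant measure. Actions of finitely generated virtually nilpotent groups are covered by work of Hirshberg and Wu \cite{HW}. But Joseph \cite{Joseph} showed that already $\ZZ\wr\ZZ$ has minimal, topologically free actions that are not essentially free. These admit no castles of F\o lner towers of almost full measure. Classifiability has been proved for particular families of such actions of wreath products \cite{GGGKN,HW}, by arguments adapted to their construction. See \cite{Gardella} for a recent survey.

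\medskip

In this paper the unit space is a Cantor set. In \S\ref{sec:mrk} we define the \emph{mean rank} $\mrk(G)\in[0,\infty]$ of a groupoid $G$. It counts the linearly independent isotropy elements that are seen, per point, along a large piece of an orbit. Our first main result, Theorem~\ref{thm:formula}, says that if $G$ is minimal, effective and amenable, has comparison and has abelian isotropy, then
\[
\rc(C^*(G))=\tfrac12\mrk(G).
\]
Thus $C^*(G)$ has finite nuclear dimension if and only if $\mrk(G)=0$. This answers the question left open by \cite{aHW} for these groupoids. It also solves \cite[Problem~A]{GGGKN} for actions of amenable groups on the Cantor set with abelian stabilisers. The inequality $\rc(C^*(G))\ge\frac12\mrk(G)$ holds for arbitrary isotropy (Theorem~\ref{thm:lower}), and Example~\ref{ex:values} shows that all values occur.

The formula has the shape of the Phillips--Toms formula, which equates the radius of comparison of the crossed product of a free minimal action with half the mean dimension; see \cite{GK,Niu} and the recent solutions of important cases in \cite{OA1,EN}. Here the unit space is zero-dimensional, and all of the dimension comes from the duals of the isotropy subgroups. The name of the invariant is borrowed from the mean rank of a module, which Li and Liang \cite{LL} identified with the mean dimension of its dual.

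\medskip

Our second main result puts no condition on the stabilisers. By Theorem~\ref{thm:normal} and Corollary~\ref{cor:solvable}, \emph{every} minimal and topologically free action of a countable virtually solvable group on the Cantor set has a classifiable crossed product. So does every such action of an amenable wreath product with non-trivial base and infinite acting group, or of a product of two infinite amenable groups. The proof exploits a normal subgroup with large centralisers. There are precedents for this in Naryshkin's extension theorem for free actions \cite{Nar}, and in the theorem of Ab\'ert, Jaikin-Zapirain and Nikolov that an infinite solvable normal subgroup forces the rank gradient to vanish along every chain with trivial intersection \cite[Theorem~4]{AJN}.

\medskip

Both results come from a local-to-global principle. For a single invariant measure the orbits can be tiled by finite sets \cite{CFW}, and Cuntz comparison reduces to a problem in matrices over the $C^*$-algebras of the isotropy subgroups. Theorem~\ref{thm:patch} glues the solutions for different measures or traces. Gluing along almost central projections is an idea from \cite{CETWW}, and for free actions the projections come from F\o lner towers \cite{KS}. Our main technical result, Theorem~\ref{thm:partition}, produces them without towers. We round a function to the values $\pm1$ by many small steps, each orthogonal to the earlier ones, somewhat as in the random walk method of discrepancy theory \cite{LM}. Each step is smoothed by a heat kernel, and amenability guarantees that the process does not stall. For the upper bound on $\rc$ we then use Toms's comparison theorem, as Niu does in \cite{Niu}. The lower bound uses Villadsen's Chern class obstruction \cite{Vil}, as Giol and Kerr do in \cite{GK}.

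\medskip

We do not treat unit spaces of positive dimension, and for general non-abelian isotropy we do not have a formula for the radius of comparison. Two recent preprints are used in the proofs: \cite{GL} supplies comparison for group actions, and \cite{EHSSTW} takes us from $\rc=0$ to finite nuclear dimension.

\section{Preliminaries}\label{sec:prelim}

We fix a second countable, Hausdorff and ample groupoid $G$ whose unit space $X$ is a Cantor set. \emph{We always assume that $G$ is minimal, effective and amenable, and that the set $M(G)$ of invariant Borel probability measures on $X$ is non-empty.} Then all orbits are infinite, and the points with trivial isotropy are dense. The algebra $A\coloneqq C^*(G)=C^*_r(G)$ is unital, separable, simple and nuclear, and it satisfies the UCT \cite{Tu}. We write $G_x=s^{-1}(x)$ and $G^x=r^{-1}(x)$, and we write $G(x)$ for the isotropy subgroup and $[x]$ for the orbit of $x$. The locally constant functions in $C_c(G)$ form a dense $*$-subalgebra $\cA$ of $A$.

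Each $\tau$ in the set $T(A)$ of tracial states restricts on $C(X)$ to a measure in $M(G)$. Conversely, $\mu\in M(G)$ is the restriction of the trace $\tau_\mu(c)=\int_X c\,d\mu$. By minimality, $\inf_{\mu}\mu(W)>0$ for each non-empty clopen set $W$. Since orbits are infinite, $\sup_\mu\mu(W)\to0$ as $W$ shrinks to a point.

We say that $G$ has \emph{comparison} if, whenever $U$ and $W$ are non-empty clopen sets with $\mu(U)<\mu(W)$ for all $\mu\in M(G)$, there is a compact open bisection with source $U$ and range inside $W$. The transformation groupoid of any action of a countably infinite amenable group on the Cantor set has comparison \cite{GL}; see also \cite{ET} for groupoids. Our assumption on $M(G)$ costs nothing, because a groupoid as above with comparison and no invariant measure has a purely infinite $C^*$-algebra \cite{Ma}.

Let $D$ be a unital nuclear $C^*$-algebra. We extend traces to matrices over $D$ using the unnormalised matrix trace. For positive $a,b\in M_\infty(D)$, we write $a\precsim b$ for Cuntz subequivalence, $[a]$ for the Cuntz class of $a$, and $d_\tau(a)=\lim_n\tau(a^{1/n})$. The \emph{radius of comparison} $\rc(D)$ of \cite{Toms06} is the infimum of those $\rho>0$ such that $a\precsim b$ whenever $d_\tau(a)+\rho<d_\tau(b)$ for all $\tau\in T(D)$. We write $c>0$ to mean that $c$ is positive and invertible. It will be convenient to encode subequivalence by inequalities between self-adjoint elements.

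\begin{lemma}\label{lem:ineq}
Let $a,b$ be self-adjoint elements of a unital $C^*$-algebra and let $\eps>0$.
\begin{enumerate}
\item If $a\le v^*bv+c$ with $c\ge0$, then $a_+\precsim b_+\oplus c$.
\item If $(a+\eps)_+\precsim b_+$, then every dense subset contains some $v$ with $v^*bv-a>0$.
\item If $p$ is a projection and $pap\ge0$, then $a+\eps+R(1-p)\ge0$ for all large $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that $a_+^3\le a_+(v^*b_+v+c)a_+$. For (b), choose $w$ with $w^*b_+w\ge a+\eps/2$. There are continuous functions $f_j$ with $f_j(b)bf_j(b)\to b_+$. Then $v=f_j(b)w$ works for large $j$, and the condition on $v$ is open. For (c), take $R\ge\|a\|+\|a\|^2/\eps$ and apply the Cauchy--Schwarz inequality to the off-diagonal corners.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $D$ be unital and nuclear, and let $a,b\in M_\infty(D)$ be positive with $b$ full. Suppose that $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(D)$. Then for each $\eps>0$ there exists $m\geq1$ with $(m+1)[(a-\eps)_+]\le m[b]$.
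\end{lemma}

\begin{proof}
By \cite[Proposition~2.1]{OPR}, it suffices to show that $f([(a-\eps)_+])<f([b])$ for every state $f$ on the Cuntz semigroup normalised at $[b]$. Since $b$ is full, we may rescale so that $f([1])=1$. The function $c\mapsto\sup_{\delta>0} f([(c-\delta)_+])$ is a lower semicontinuous dimension function \cite[Proposition~4.1]{Ror}, and so equals $d_\tau$ for some $\tau\in T(D)$ \cite{BH,Haa}. Then $f([(a-\eps)_+])\le d_\tau(a)<d_\tau(b)\le f([b])$.
\end{proof}

The next lemma is a standard Positivstellensatz; see \cite[Theorem~1]{Ozawa}. We will apply it to matrices over group algebras and over algebraic crossed products.

\begin{lemma}\label{lem:sos}
Let $\mathcal D$ be a unital $*$-algebra spanned by its unitaries. Suppose that $c=c^*\in\mathcal D$ satisfies $c>0$ in the enveloping $C^*$-algebra. Then $c=\delta+\sum_{i=1}^pc_i^*c_i$ for some $\delta>0$ and $c_i\in\mathcal D$.
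\end{lemma}

Finally, \cite[Theorem~A]{EHSSTW} states that for a simple, separable, nuclear and non-elementary $C^*$-algebra the following are equivalent: finite nuclear dimension, nuclear dimension at most $1$, $\cZ$-stability, and almost unperforation of the Cuntz semigroup. For our algebra $A$, almost unperforation is equivalent to $\rc(A)=0$. One direction is Lemma~\ref{lem:stable}. For the other, if $b\neq0$ and $(m+1)[a]\le m[b]$, then $d_\tau(b)-d_\tau(a)\ge d_\tau(b)/(m+1)$, which is bounded away from zero by simplicity. Hence
\begin{equation}\label{eq:TW}
\begin{aligned}
\rc(A)=0&\ \Longrightarrow\ \dim_\nuc(A)\le1\text{ and $A$ is classifiable},\\
\rc(A)>0&\ \Longrightarrow\ \dim_\nuc(A)=\infty.
\end{aligned}
\end{equation}

\section{Almost invariant clopen partitions}\label{sec:partitions}

A \emph{full bisection} is a compact open bisection with range and source $X$. The full bisections form a countable group acting on $X$, and they cover $G$ because the orbits are infinite. The indicator function of a full bisection $g$ is a unitary $u_g\in\cA$.

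In this section and the next, $\Gamma$ is a group of full bisections that covers $G$, and $N$ is a normal subgroup of $\Gamma$ such that
\begin{equation}\label{eq:C}
\text{the centraliser in $\Gamma$ of each finite subset of $N$ has no finite orbit in $X$.}
\end{equation}
We let $\cB$ be the span of the elements $1_Uu_g$ with $U$ clopen and $g\in N$. This is a $*$-subalgebra of $\cA$ normalised by each $u_g$ with $g\in\Gamma$. The choice $N=\{1\}$ is always allowed, and it is the only one needed before \S\ref{sec:solvable}.

\begin{thm}\label{thm:partition}
Let $S\subset\Gamma$ and $\cF\subset\cB$ be finite, let $\eps>0$, and let $m$ be a power of $2$. Then there is a clopen partition $P_1,\dots,P_m$ of $X$ such that
\[
\mu(gP_i\mathbin{\triangle}P_i)<\eps\quad\text{and}\quad\Big|\tau(1_{P_i}c)-\frac{\tau(c)}m\Big|<\eps
\]
for all $i$, $g\in S$, $c\in\cF$, $\mu\in M(G)$ and $\tau\in T(A)$.
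\end{thm}

We begin with a version that makes no claim about invariance.

\begin{lemma}\label{lem:divide}
Let $\cF\subset\cB$ be finite, let $\lambda\in[0,1]$ and let $\eps>0$. Then there is a clopen set $C$ such that $|\tau((1_C-\lambda)c)|<\eps$ for all $c\in\cF$ and $\tau\in T(A)$.
\end{lemma}

\begin{proof}
We may assume that $\cF=\{1_Uu_g:U\in\mathcal U,\ g\in S\}$, where $\mathcal U$ is a clopen partition and $S\subset N$ is finite. Let $H$ be the centraliser of $S$, and fix an integer $l>1/\eps$. By a \emph{tower} we mean a finite family of disjoint $H$-translates of a clopen set, called its base.

By \eqref{eq:C}, we can cover $X$ by clopen sets $V_1,\dots,V_p$ such that each $V_i$ has $l$ disjoint translates $g_{i,1}V_i,\dots,g_{i,l}V_i$ with $g_{i,j}\in H$. For $i=1,\dots,p$ in turn, form a tower with these group elements over the set of $x\in V_i$ for which no $g_{i,j}x$ lies in an earlier tower. Every point left over has an $H$-translate in one of the towers. So the leftover set is a finite disjoint union of translates of clopen subsets of the bases. Subdivide the bases and attach these sets as extra levels. We obtain a partition of $X$ into towers of height at least $l$, and we may assume that each level lies in a single member of $\mathcal U$.

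If $V$ is a base, $h\in H$ and $g\in S$, then $\tau(1_{hV}u_g)=\tau(1_Vu_g)$, because $u_h$ commutes with $u_g$. This number has modulus at most $\tau(1_V)$. In each tower, and for each $U\in\mathcal U$, put into $C$ exactly $\lfloor\lambda j\rfloor$ of the $j$ levels that lie in $U$. Then $|\tau((1_C-\lambda)1_Uu_g)|$ is at most the total measure of the bases, which is at most $1/l$.
\end{proof}

Now fix a non-empty finite set $S\subset\Gamma$ and put
\[
L=\frac1{4|S|}\sum_{g\in S}(1-u_g)^*(1-u_g)\in\cA.
\]
Then $0\le L\le1$ in $A$, and $1-L$ is a non-negative function on $G$ whose sum over each $G^x$ is $1$. The algebra $\cA$ acts on locally constant functions on $X$ by
\[
(c\cdot f)(x)=\sum_{\gamma\in G^x}c(\gamma)f(s(\gamma)).
\]
In particular, $u_g\cdot f=u_gfu_g^*$. For each $\mu\in M(G)$ this action extends to a $*$-representation on $L^2(X,\mu)$, whose norm we denote by $\|\cdot\|_\mu$. We put
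\[
\cE_\mu(f)=\langle L\cdot f,f\rangle_\mu=\frac1{4|S|}\sum_{g\in S}\|u_g\cdot f-f\|_\mu^2 .
\]
The next lemma moves a function towards the values $\pm1$, for all measures at once, while keeping $\cE_\mu$ under control.

\begin{lemma}\label{lem:phase}
Let $\eta,\kappa\in(0,1/4)$, and let $h\colon X\to[-1,1]$ be locally constant with $\cE_\mu(h)\le\kappa\eta^2/64$ for all $\mu\in M(G)$. Let $\cF\subset\cB$ be finite and let $\theta>0$. Then there is a locally constant $h'\colon X\to[-1,1]$ such that, for all $c\in\cF$, $\tau\in T(A)$ and $\mu\in M(G)$,
\[
|\tau((h'-h)c)|<\theta,\qquad \cE_\mu(h')\le2\kappa,\qquad
\|h'\|_\mu^2\ge\min\{1-4\eta,\ \|h\|_\mu^2+\eta^2/64\}.
\]
\end{lemma}

\begin{proof}
Since $G$ is amenable, there is a non-negative function $\xi\in C_c(G)$ such that
\[
\sum_{\gamma\in G^x}\xi(\gamma)^2=1\quad\text{and}\quad\sum_{\gamma\in G^x}|(u_g\xi-\xi)(\gamma)|^2\le\frac\kappa4\qquad(x\in X,\ g\in S).
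\]
Its norm $\|\xi\|$ in $A$ is at least $1$. For $n\ge1$ put
\[
\delta=\eta^2\|\xi\|^{-2}(1-\kappa/4)^{2n}\quad\text{and}\quad J=\lceil16/(\eta\delta)^2\rceil .
\]
Since $(1-\kappa/4)^2>1-\kappa$, we can fix $n$ so large that $J(1-\kappa)^{2n}<\kappa/128$.

We construct functions $h=h_0,h_1,\dots,h_J=h'$. Given $h_j$, put
\[
Y=\{x:|h_j(x)|\le1-\eta\},\qquad Q=1_Y(1-L)1_Y,\qquad w=1_C-\delta/4,\qquad v=Q^n\cdot w,
\]
where the clopen set $C$ will be supplied by Lemma~\ref{lem:divide}. Set $h_{j+1}=h_j+\eta v$. The function $v$ is supported in $Y$ and satisfies $|v|\le1$, so $|h_{j+1}|\le1$.

Write $Q^n=\sum_if_iu_{g_i}$ with $g_i\in\Gamma$ and $f_i$ locally constant on $X$. For $c\in\cB$ we have
\[
\tau(vc)=\sum_i\tau(w\,u_{g_i}^*cf_iu_{g_i}),
\]
and the elements $u_{g_i}^*cf_iu_{g_i}$ lie in $\cB$ and do not depend on $C$. So we can choose $C$ to make $\tau(vc)$ as small as we please, uniformly in $\tau$, for all $c\in\cF\cup\{h_j,L\cdot h_j\}$. We can do the same simultaneously for $\tau(w)$ and $\tau(w\,Q^{2n}|_X)$. Below, $\approx$ and $\gtrsim$ indicate errors that are uniform in $\mu$ and can be made arbitrarily small in this way. Since $J$ is fixed in advance, the same applies to the sums of these errors over $j$. In particular, we can arrange the first assertion of the lemma. Also
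\begin{equation}\label{eq:orth}
\|h_{j+1}\|_\mu^2\approx\|h_j\|_\mu^2+\eta^2\|v\|_\mu^2\quad\text{and}\quad
\cE_\mu(h_{j+1})\approx\cE_\mu(h_j)+\eta^2\cE_\mu(v).
\end{equation}

Since $v=1_Yv$, we have $\cE_\mu(v)=\langle(1-Q)Q^{2n}\cdot w,w\rangle_\mu$. Now $0\le Q\le1$, and $(1-t)t^{2n}\le\kappa t^{2n}+(1-\kappa)^{2n}$ for $t\in[0,1]$. Thus $\cE_\mu(v)\le\kappa\|v\|_\mu^2+(1-\kappa)^{2n}$. Summing \eqref{eq:orth} and using the choice of $n$ gives
\begin{equation}\label{eq:energy}
\cE_\mu(h_j)\le\kappa\eta^2/32+\kappa\big(\|h_j\|_\mu^2-\|h\|_\mu^2\big)\qquad(0\le j\le J).
\end{equation}
This proves the second assertion.

For the third, fix $\mu$. We claim that if
\begin{equation}\label{eq:active}
\|h_j\|_\mu\le1-2\eta\quad\text{and}\quad\cE_\mu(h_j)\le\kappa\eta^2/16,
\end{equation}
then $\|v\|_\mu^2\gtrsim\delta^2/8$. The function $\psi=(1-\eta-|h_j|)_+$ is supported in $Y$. It satisfies $\|\psi\|_\mu\ge\eta$ and $\cE_\mu(\psi)\le\cE_\mu(h_j)\le\frac\kappa{16}\|\psi\|_\mu^2$. Consider $\zeta=\psi\xi$ as a vector in the GNS space of $\tau_\mu$. Then $\|\zeta\|_2=\|\psi\|_\mu$, and
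\[
u_g\zeta-\zeta=(u_g\cdot\psi-\psi)\,u_g\xi+\psi\,(u_g\xi-\xi).
\]
Therefore
\[
\langle L\zeta,\zeta\rangle\le2\cE_\mu(\psi)+\tfrac\kappa8\|\psi\|_\mu^2\le\tfrac\kappa4\|\zeta\|_2^2 .
\]
Since $\zeta=1_Y\zeta$, we get $\langle Q\zeta,\zeta\rangle\ge(1-\kappa/4)\|\zeta\|_2^2$. Jensen's inequality now gives
\[
\eta^2(1-\kappa/4)^{2n}\le\langle Q^{2n}\zeta,\zeta\rangle=\tau_\mu(Q^n\zeta\zeta^*Q^n)\le\|\xi\|^2\tau_\mu(Q^{2n}),
\]
that is, $\tau_\mu(Q^{2n})\ge\delta$. The function $Q^{2n}$ on $G$ is non-negative, and $Q^{2n}\cdot1\le1$. Hence
\[
\|v\|_\mu^2=\langle Q^{2n}\cdot w,w\rangle_\mu\ge\int_CQ^{2n}(x)\,d\mu(x)-\frac\delta2\mu(C)\approx\frac\delta4\tau_\mu(Q^{2n})-\frac{\delta^2}8\ge\frac{\delta^2}8,
\]
as claimed.

If \eqref{eq:active} held for all $j<J$, then \eqref{eq:orth} would give $\|h_J\|_\mu^2\gtrsim J\eta^2\delta^2/8\ge2$, which is impossible. So \eqref{eq:active} fails for some $j$. For that $j$, either $\|h_j\|_\mu^2>(1-2\eta)^2$ or, by \eqref{eq:energy}, $\|h_j\|_\mu^2>\|h\|_\mu^2+\eta^2/32$. Since $\|h_J\|_\mu^2\gtrsim\|h_j\|_\mu^2$, the third assertion follows.
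\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
First let $m=2$, and let $\eta>0$ be small. Put $p=\lceil64/\eta^2\rceil$, $\kappa_p=\eta$ and $\kappa_j=\kappa_{j+1}\eta^2/128$ for $1\le j<p$. Starting from the zero function, apply Lemma~\ref{lem:phase} with $\kappa_1,\dots,\kappa_p$ in turn. We obtain a locally constant $h\colon X\to[-1,1]$ with
\[
\cE_\mu(h)\le2\eta,\qquad\|h\|_\mu^2\ge1-4\eta,\qquad|\tau(hc)|<\eta
\]
for all $\mu$, $\tau$ and $c\in\cF$. Put $P_1=\{h\ge0\}$, $P_2=\{h<0\}$ and $h^\sharp=1_{P_1}-1_{P_2}$. Then $\|h^\sharp-h\|_\mu^2\le1-\|h\|_\mu^2\le4\eta$. Hence
\[
\frac1{|S|}\sum_{g\in S}\mu(gP_1\mathbin{\triangle}P_1)=\cE_\mu(h^\sharp)\le12\eta\quad\text{and}\quad|\tau(h^\sharp c)|\le\eta+2\sqrt\eta\,\|c\|.
\]
This proves the theorem for $m=2$. To pass from $m$ to $2m$, apply the case $m=2$ to the set $\{1_{P_i}c:i\le m,\ c\in\cF\}$ and take the common refinement.
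\end{proof}

\section{A local-to-global principle for comparison}\label{sec:local}

Let $a,b\in M_k(\cA)$ be self-adjoint. A \emph{partial comparison} of $a$ with $b$ is a triple $(v,d,Y)$, where $v\in M_k(\cA)$, $d\in M_k(\cB)$ is positive, $Y\subset X$ is clopen, and
\[
1_Y(v^*bv+d-a)1_Y\ge0 .
\]
Its \emph{cost} at $\tau\in T(A)$ is $\tau(d)+\tau(1_{X\setminus Y})$. By Lemma~\ref{lem:ineq}(c), $a-\eps\le v^*bv+d+R\,1_{X\setminus Y}$ for large $R$, so Lemma~\ref{lem:ineq}(a) gives
\[
(a-2\eps)_+\precsim b_+\oplus(d-\eps)_+\oplus(1_{X\setminus Y}\otimes1_k)\qquad(\eps>0).
\]
Suppose that $G$ has comparison and that $W$ is a non-empty clopen set. Split $W$ into $k$ non-empty clopen pieces. If the cost is at every trace less than a positive constant that depends only on $k$ and $W$, then $X\setminus Y$ can be moved into each piece, and so
\begin{equation}\label{eq:partial}
(a-2\eps)_+\precsim b_+\oplus(d-\eps)_+\oplus1_W\qquad(\eps>0).
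\end{equation}

\begin{thm}\label{thm:patch}
Let $a,b\in M_k(\cA)$ be self-adjoint and let $\eta>0$. Suppose that for each $\tau\in T(A)$ there is a partial comparison of $a$ with $b$ whose cost at $\tau$ is less than $\eta$. Then there is a single partial comparison whose cost is less than $\eta$ at every $\tau\in T(A)$. If the given ones have $d=0$, then so does the new one.
\end{thm}

\begin{proof}
Costs are continuous affine functions on the compact convex set $T(A)$. So there are finitely many of the given partial comparisons whose costs $f_1,\dots,f_p$ satisfy $\min_if_i<\eta$. Separating the range of $(f_1,\dots,f_p)$ from $[\eta,\infty)^p$ gives a convex combination of the $f_i$ that is everywhere less than $\eta$. We may take its coefficients to be dyadic. Allowing repetitions, we obtain partial comparisons $(v_i,d_i,Y_i)$ for $1\le i\le m$, with $m$ a power of $2$, such that
\[
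\max_{\tau\in T(A)}\frac1m\sum_{i=1}^m\tau(z_i)<\eta.
\]
Here $z_i\in\cB$ is the sum of $1_{X\setminus Y_i}$ and the diagonal entries of $d_i$.

Choose a finite set $S\subset\Gamma$ that covers the supports of $a$ and of all the $v_j^*bv_i$. Apply Theorem~\ref{thm:partition} to $S$, the $z_i$ and a small $\eps$. Put $P_i^\circ=\{x\in P_i:Sx\subset P_i\}$ and $Y_i'=P_i^\circ\cap Y_i$, and define
\[
v=\sum_iv_i1_{P_i},\qquad d=\sum_i1_{P_i}d_i1_{P_i},\qquad Y=\bigcup_iY_i'.
\]
No arrow in $S$ joins $Y_i'$ to $Y_j'$ when $i\ne j$. Therefore
\[
1_Y(v^*bv+d-a)1_Y=\sum_i1_{Y_i'}(v_i^*bv_i+d_i-a)1_{Y_i'}\ge0 .
\]
The cost of $(v,d,Y)$ at $\tau$ is at most $\sum_i\tau(1_{P_i}z_i)+\sum_i\tau(1_{P_i\setminus P_i^\circ})$. If $\eps$ is small enough, this is less than $\eta$ for all $\tau$.
\end{proof}

We now explain how to find partial comparisons for one measure. Choose arrows $t_y$ from $x$ to $y$, one for each $y\in[x]$. Then $A$ acts on the Hilbert module $\ell^2([x])\otimes C^*(G(x))$ by the representation $\pi_x$ with matrix entries
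\[
\pi_x(c)_{y,z}=\sum_{\gamma\in G^y\cap G_z}c(\gamma)\,t_y^{-1}\gamma t_z\qquad(c\in\cA).
\]
For a finite set $F\subset[x]$, let $c_F\in M_{|F|}(C^*(G(x)))\cong C^*(G|_F)$ be the compression of $\pi_x(c)$ to $F$. If $c\in\cA$, then $c_F$ is just the restriction of $c$ to the discrete groupoid $G|_F$. We use the same notation for matrices over $A$.

For compact $K\subset G$ put $\partial_KF=\{y\in F:r(Ky)\not\subset F\}$. A sequence $(F_n)$ of finite subsets of an orbit is a \emph{F\o lner sequence} if $|\partial_KF_n|/|F_n|\to0$ for every compact $K$.

\begin{lemma}\label{lem:gap}
Let $a,b\in M_k(\cA)$ be self-adjoint, and let $\eps>0$ and $\rho\ge0$. Suppose that
\begin{equation}\label{eq:gap}
d_\tau((a+2\eps)_+)+\rho<d_\tau(b_+)\qquad\text{for all }\tau\in T(A).
\end{equation}
Let $(F_n)$ be a F\o lner sequence in $[x]$. Then, for all large $n$ and all $\sigma\in T(C^*(G(x)))$,
\[
d_\sigma((a_{F_n}+\eps)_+)+\rho|F_n|<d_\sigma((b_{F_n})_+).
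\]
\end{lemma}

\begin{proof}
Let $f\colon\mathbf R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-2\eps]$ and equal to $1$ on $[-\eps,\infty)$. Since $T(A)$ is compact, there is a continuous $g\colon\mathbf R\to[0,1]$ vanishing on $(-\infty,0]$ such that $\tau(f(a))+\rho<\tau(g(b))$ for all $\tau$. Suppose that the conclusion fails along a subsequence, for traces $\sigma_n$. Then
\begin{equation}\label{eq:gapfail}
\sigma_n(f(a_{F_n}))+\rho|F_n|\ge\sigma_n(g(b_{F_n})).
\end{equation}
Passing to a further subsequence, the states $c\mapsto\sigma_n(c_{F_n})/|F_n|$ converge to a state $\tau$ on $A$. For $c,c'\in\cA$, the matrices $(cc')_{F_n}-c_{F_n}c'_{F_n}$ are uniformly bounded and have $o(|F_n|)$ non-zero columns. It follows that $\tau$ is a trace and that $\sigma_n(p(a_{F_n}))/|F_n|\to\tau(p(a))$ for every polynomial $p$, and likewise for $b$. By uniform approximation the same holds for $f$ and $g$. Now \eqref{eq:gapfail} gives $\tau(f(a))+\rho\ge\tau(g(b))$, a contradiction.
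\end{proof}

Fix $\mu\in M(G)$. Since $G$ is amenable, its orbit equivalence relation $R_G$ is $\mu$-amenable \cite[\S5.3]{ADR}. By \cite{CFW}, on an invariant conull set $R_G$ is generated by a single Borel automorphism, and it is the increasing union of Borel equivalence relations $E_n$ with finite classes. We call $(E_n)$ an \emph{exhaustion} for $\mu$. Averaging over the classes $E_n[x]$ is a conditional expectation $\EE_n$. By the reverse martingale theorem, $\EE_nf$ converges almost everywhere, for bounded $f$, to the conditional expectation $\EE_\infty f$ onto the invariant functions.

Let $a,b\in M_k(\cA)$ be self-adjoint. A \emph{tiling} of a Borel set $Y$ is a Borel equivalence relation on $Y$ whose classes, the \emph{tiles}, are finite subsets of orbits, such that no arrow in the support of $a$ or $b$ joins two distinct tiles.

\begin{lemma}\label{lem:tiles}
Let $(E_n)$ be an exhaustion for $\mu$. There are Borel sets $D_n$ increasing to a conull set such that the sets $F_n(x)=E_n[x]\cap D_n$ form a tiling of $D_n$. For almost every $x$, the sequence $(F_n(x))$ is F\o lner and $|F_n(x)|/|E_n[x]|\to1$.
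\end{lemma}

\begin{proof}
For compact open $K$, the sets $D_n^K=\{y:r(Ky)\subset E_n[y]\}$ increase to a conull set. Let $f_n$ be the indicator function of $X\setminus D_n^K$. Then $\limsup_n\EE_nf_n\le\EE_\infty f_m$ for every $m$, and so $\EE_nf_n\to0$ almost everywhere. Letting $K$ run through a sequence exhausting $G$ shows that $(E_n[x])$ is F\o lner for almost every $x$. Now take $D_n=D_n^K$, where $K$ contains the supports of $a$ and $b$. Removing a proportion $o(1)$ of the points from a F\o lner sequence leaves a F\o lner sequence.
\end{proof}

We call a finite subset $F$ of an orbit \emph{good} for $(a,b)$ if there is a finitely supported $v_F\colon G|_F\to M_k$ with $v_F^*b_Fv_F-a_F>0$. By Lemma~\ref{lem:sos}, this holds if and only if there is an identity
\begin{equation}\label{eq:cert}
v_F^*b_Fv_F-a_F=\delta+\sum_{i=1}^pc_{F,i}^*c_{F,i}
\end{equation}
between finitely supported functions on $G|_F$, with $\delta>0$. Once the supports are fixed, \eqref{eq:cert} is a system of polynomial equations. The system depends only on a finite partial multiplication table and on values of $a$ and $b$, so only countably many systems occur. Fix one solution of each solvable system. Then every $F$ has only countably many candidates for \eqref{eq:cert}. By the Lusin--Novikov theorem, goodness is a Borel condition and the identities \eqref{eq:cert} can be chosen in a Borel way.

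\begin{prop}\label{prop:good}
Suppose that $G$ has comparison, and let $a,b\in M_k(\cA)$ be self-adjoint. Suppose that for every $\mu\in M(G)$ and $\eta>0$, some Borel set $Y$ with $\mu(Y)>1-\eta$ has a tiling by good tiles. Then $(a-\eps)_+\precsim b_+\oplus1_W$ for every $\eps>0$ and every non-empty clopen set $W$.
\end{prop}

\begin{proof}
Fix $\mu$, $\eta$ and $Y$. Choose identities \eqref{eq:cert} for the tiles in a Borel way, and absorb $\delta$ into the sum. The functions $v_F$ and $c_{F,i}$ assemble into Borel functions $v$ and $c_i$ on $G$. After discarding tiles of small total measure, there are finitely many $c_i$, and all of these functions have finite range and are supported in one compact open set $K$. No arrow in the support of $a$ or $b$ joins distinct tiles, and so
\[
1_Y(v^*bv-a)1_Y=\sum_ic_i^*c_i
\]
as functions on $G$.

The measure $\nu(Z)=\int|Z\cap G_x|\,d\mu(x)$ on $G$ is finite on compact sets and invariant under inversion. By regularity, there are $v',c_i'\in M_k(\cA)$ supported in $K$ and a clopen set $Y'$ such that $v'$, $c_i'$ and $1_{Y'}$ agree with $v$, $c_i$ and $1_Y$ off a set of arbitrarily small $\nu$-measure. The fibres of a compact set have bounded cardinality. Hence
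\[
e=1_{Y'}(v'^*bv'-a)1_{Y'}-\sum_ic_i'^*c_i'\in M_k(\cA)
\]
is supported on a compact open set of arbitrarily small $\nu$-measure. Put $Y''=Y'\setminus r(\supp e)$. Then $1_{Y''}e=0$, so $(v',0,Y'')$ is a partial comparison, and we can arrange that $\mu(Y'')>1-\eta$. Its cost is less than $\eta$ at every trace that restricts to $\mu$. The result now follows from Theorem~\ref{thm:patch} and \eqref{eq:partial}.
\end{proof}

The extra summand $1_W$ is harmless because $G$ is effective.

\begin{lemma}\label{lem:criterion}
Let $\rho\ge0$. Suppose that $(a-\eps)_+\precsim b_+\oplus1_W$ whenever $W$ is a non-empty clopen set and $a$, $b$ and $\eps$ satisfy \eqref{eq:gap}. Then $\rc(A)\le\rho$.
\end{lemma}

\begin{proof}
Let $\rho'>\rho$, and let $a_0,b_0\in M_k(A)$ be positive with $d_\tau(a_0)+\rho'<d_\tau(b_0)$ for all $\tau$. Some diagonal entry $c$ of $b_0$ is non-zero, and $c\precsim b_0$. Choose $x\in X$ with trivial isotropy at which the canonical conditional expectation of $c$ takes a value $t>0$. Then $\|1_Wc1_W-t1_W\|\to0$ as the clopen set $W$ shrinks to $x$. So we can choose $W$ with $1_W\precsim b_0$ and $\sup_\mu\mu(W)<\rho'-\rho$.

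Let $e$ be a projection equivalent to $1_W$ in the hereditary subalgebra generated by $b_0$, and put $b_1=(1-e)b_0(1-e)$. Then $e+b_1$ lies in this hereditary subalgebra, and $b_0\le2\|b_0\|e+2b_1$. Thus $[b_0]=[b_1]+[1_W]$, and $d_\tau(a_0)+\rho<d_\tau(b_1)$ for all $\tau$.

Let $\eps>0$. By compactness of $T(A)$, there is $\delta>0$ with $d_\tau((a_0-\eps)_+)+\rho<d_\tau((b_1-\delta)_+)$ for all $\tau$. Choose self-adjoint $a,b\in M_k(\cA)$ with $a_0-4\eps\le a\le a_0-3\eps$ and $b_1-\delta\le b\le b_1$. By Lemma~\ref{lem:ineq}(a), these satisfy \eqref{eq:gap}, and
\[
(a_0-5\eps)_+\precsim(a-\eps)_+\precsim b_+\oplus1_W\precsim b_1\oplus1_W\precsim b_0.
\]
Since $\eps$ is arbitrary, $a_0\precsim b_0$.
\end{proof}

\section{The mean rank of the isotropy}\label{sec:mrk}

In this section the isotropy subgroups are arbitrary and we do not assume comparison. Put $V(x)=G(x)^{\mathrm{ab}}\otimes\QQ$. Conjugation by an arrow from $y$ to $x$ gives an isomorphism $V(y)\to V(x)$ that does not depend on the arrow, and we use it to identify these spaces along each orbit. For a compact set $K\subset G$ and a finite set $F\subset[x]$, let $\rk_K(F)$ be the dimension of the subspace of $V(x)$ spanned by $\bigcup_{y\in F}K\cap G(y)$. This is a monotone and subadditive function of $F$, bounded by a constant multiple of $|F|$.

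\begin{definition}\label{def:mrk}
The \emph{mean rank} of $G$ is
\[
\mrk(G)=\sup_{\mu\in M(G)}\ \sup_K\ \inf_E\int_X\frac{\rk_K(E[x])}{|E[x]|}\,d\mu(x),
\]
where $K$ ranges over the compact subsets of $G$, and $E$ ranges over the Borel equivalence relations on $X$ that are contained in $R_G$ and have finite classes. We write $\mrk_K(\mu)$ for the infimum.
\end{definition}

\begin{lemma}\label{lem:mrk}
Let $(E_n)$ be an exhaustion for $\mu$, let $K$ be compact, and put $\beta_n(x)=\rk_K(E_n[x])/|E_n[x]|$. Then $\int\beta_n\,d\mu$ decreases to $\mrk_K(\mu)$, and $\limsup_n\beta_n\le\mrk(G)$ almost everywhere.
\end{lemma}

\begin{proof}
By subadditivity, the integral in Definition~\ref{def:mrk} decreases as $E$ increases. For any $E$, the integrals for $E\cap E_n$ converge to the integral for $E$ by dominated convergence. This gives the first statement.

For $n\ge m$, subadditivity gives $\beta_n\le\EE_n\beta_m$. So the functions $\EE_\infty\beta_m$ decrease to an invariant function $\beta_\infty$, and $\limsup_n\beta_n\le\beta_\infty$. Suppose that the invariant set $\{\beta_\infty>\mrk(G)\}$ has positive measure, and let $\mu'\in M(G)$ be the normalised restriction of $\mu$ to it. Applying the first statement to $\mu'$ gives $\mrk_K(\mu')=\int\beta_\infty\,d\mu'>\mrk(G)$, which is absurd.
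\end{proof}

\begin{thm}\label{thm:lower}
We have $\rc(C^*(G))\ge\frac12\mrk(G)$. In particular, if $\mrk(G)>0$, then $C^*(G)$ has infinite nuclear dimension.
\end{thm}

The obstruction that we use is Villadsen's \cite{Vil}. Let $p\in M_2(C(\TT^2))$ be a rank-one projection whose first Chern class generates $H^2(\TT^2;\ZZ)$. For elements $g,h$ of an abelian group $\Lambda$, let $p(g,h)\in M_2(C^*(\Lambda))$ be the image of $p$ under the homomorphism $C(\TT^2)=C^*(\ZZ^2)\to C^*(\Lambda)$ that sends the generators to $g$ and $h$.

\begin{lemma}\label{lem:chern}
Let $g_1,h_1,\dots,g_n,h_n$ be linearly independent elements of a torsion-free abelian group $\Lambda$. If $1_l\precsim\bigoplus_{i=1}^np(g_i,h_i)\oplus1_{l'}$ over $C^*(\Lambda)$, then $l\le l'$.
\end{lemma}

\begin{proof}
The subequivalence holds over some finitely generated subgroup, so we may assume that $\hat\Lambda$ is a torus. Its rational cohomology is the exterior algebra of $\Lambda\otimes\QQ$. The bundle defined by the right-hand side has rank $n+l'$, and its $n$th Chern class is $\pm g_1\wedge h_1\wedge\dots\wedge g_n\wedge h_n\ne0$. The complement of a trivial subbundle of rank $l$ has the same Chern classes, and so has rank at least $n$.
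\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $\rho>\rc(A)$. Fix $\mu$, $K$ and $\eta>0$, and put $\beta=\mrk_K(\mu)$. We will show that $\beta/2\le\rho+10\eta$. Let $(E_n)$ be an exhaustion for $\mu$. Choose $m$ with $\int\beta_m\,d\mu<\beta+\eta$ and $\int|E_m[x]|^{-1}\,d\mu<\eta$.

In each $E_m$-class $F$ choose, in a Borel way, a point $z$ and a list of elements of $G(z)$ that gives a basis of the space defining $\rk_K(F)$. Discard at most one element and arrange the rest in pairs. Sort the pairs by their position in the list and by full bisections that contain them. This gives countably many Borel sets $Z_j$ and full bisections $g_j,h_j$ such that the pairs are exactly $(g_{j,z},h_{j,z})$ for $z\in Z_j$, where $g_{j,z}$ denotes the arrow of $g_j$ with source $z$. We have $2\sum_j\mu(Z_j)<\beta+\eta$. Now keep only finitely many $j$, approximate $Z_j$ by a clopen set $U_j$, and replace $Z_j$ by $Z_j\cap U_j$. We can do this so that $\sum_j\mu(Z_j)$ drops by less than $\eta/2$ and $\sum_j\mu(U_j\setminus Z_j)<\eta$.

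Let $n\ge m$ and let $F$ be an $E_n$-class. There are $k(F)=\sum_j|F\cap Z_j|$ remaining pairs over $F$; write the dimension of their span as $2k(F)-e(F)$. For a function $\phi$ of $E_n$-classes, write $\bar\phi=\int\phi(E_n[x])/|E_n[x]|\,d\mu(x)$. The span falls short of dimension $\rk_K(F)$ by at most the number of elements discarded over $F$. So $2\bar k-\bar e\ge\beta-2\eta$. Since $2\bar k=2\sum_j\mu(Z_j)<\beta+\eta$, we get
\begin{equation}\label{eq:pairs}
\bar e<3\eta\quad\text{and}\quad\sum_j\mu(U_j)\ge\bar k\ge\beta/2-\eta .
\end{equation}

The quotient map from the full $C^*$-algebra of the free group on two generators onto $C(\TT^2)$ has a unital completely positive section \cite{CE}. Compose this section with the homomorphism that sends the generators to $u_{g_j}$ and $u_{h_j}$, and apply the result to the entries of $p$. We obtain a positive contraction $p_j\in M_2(A)$ whose diagonal entries sum to $1$. Put $b_j=1_{U_j}p_j1_{U_j}$. Then $d_\tau(b_j)\ge\tau(b_j)=\tau(1_{U_j})$ for all $\tau$. By Lemma~\ref{lem:divide}, there is a diagonal projection $q\in M_\infty(C(X))$ with $\rho<\tau(q)<\rho+\eta$ for all $\tau$. Put
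\[
a=\bigoplus_j1_{U_j}\quad\text{and}\quad b=\bigoplus_jb_j\oplus q.
\]
Then $d_\tau(a)+\rho<d_\tau(b)$ for all $\tau$, and hence $a\precsim b$. Choose a matrix $v$ over $\cA$ with $\|v^*bv-a\|<1$, and let $K'$ be its support.

Let $F\subset[x]$ be an $E_n$-class and put $F^\circ=F\setminus\partial_{K'}F$. The operator $\pi_x(v)$ maps vectors supported on $F^\circ$ to vectors supported on $F$. So compressing to $F^\circ$ shows that $a_{F^\circ}\precsim b_F$. Here $a_{F^\circ}$ is a trivial projection of rank $\sum_j|F^\circ\cap U_j|$. Push this subequivalence forward to $C^*(\Lambda)$, where $\Lambda$ is the image of $G(x)$ in $V(x)$. For $z\in F\cap Z_j$, the coordinate $z$ reduces the images of $u_{g_j}$, $u_{h_j}$ and $1_{U_j}$, and the first two commute there. Thus the image of $(b_j)_F$ is the direct sum of the projections $p(g_{j,z},h_{j,z})$ for $z\in F\cap Z_j$ and a positive matrix of size $2|F\cap(U_j\setminus Z_j)|$.

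After omitting at most $e(F)$ pairs, the elements of the remaining pairs over $F$ are linearly independent. Bound the projection of each omitted pair by $1_2$. Lemma~\ref{lem:chern} then gives
\[
\sum_j|F^\circ\cap U_j|\le2e(F)+2\sum_j|F\cap(U_j\setminus Z_j)|+\sum_{y\in F}\rank q(y).
\]
Divide by $|F|$, integrate, and let $n\to\infty$. Using \eqref{eq:pairs}, we obtain $\beta/2-\eta\le6\eta+2\eta+\rho+\eta$, as required. The last statement of the theorem follows from \eqref{eq:TW}.
\end{proof}

\section{Nuclear dimension of $C^*$-algebras of groupoids with abelian isotropy}\label{sec:abelian}

For abelian isotropy the bound of Theorem~\ref{thm:lower} is attained. The input from topology is the following case of \cite[Theorem~4.6]{Toms09}. Let $Z$ be a compact metrisable space of finite dimension, and let $a,b\in M_l(C(Z))$ be positive. If $\rank a(z)+\frac12\dim Z\le\rank b(z)$ for all $z\in Z$, then $a\precsim b$.

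\begin{thm}\label{thm:formula}
Let $G$ be a second countable, Hausdorff, minimal, effective and amenable ample groupoid with Cantor unit space and an invariant probability measure. Suppose that $G$ has comparison and that its isotropy subgroups are abelian. Then
\[
\rc(C^*(G))=\tfrac12\mrk(G).
\]
If $\mrk(G)=0$, then $C^*(G)$ is classifiable and has nuclear dimension at most $1$. Otherwise its nuclear dimension is infinite.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:lower} and \eqref{eq:TW}, it suffices to show that $\rc(A)\le\rho$ whenever $\rho>\frac12\mrk(G)$. Let $a$, $b$ and $\eps$ satisfy \eqref{eq:gap}. By Lemma~\ref{lem:criterion}, we need only verify the hypothesis of Proposition~\ref{prop:good}. Fix $\mu$, an exhaustion $(E_n)$, and tiles $F_n(x)$ as in Lemma~\ref{lem:tiles}.

On an invariant conull set, $R_G$ is generated by an aperiodic Borel automorphism. Lifting this automorphism to a Borel family of arrows and taking products gives a Borel homomorphism $t\colon R_G\to G$ such that $t(y,z)$ is an arrow from $z$ to $y$. We use the arrows $t_y=t(y,x)$ to define $\pi_x$. For an arrow $\gamma$ from $z$ to $y$, put $\gamma^\circ=t(z,y)\gamma\in G(z)$. Then $t_y^{-1}\gamma t_z=t_z^{-1}\gamma^\circ t_z$.

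Let $K$ be a compact set containing the supports of $a$ and $b$. For a finite set $F\subset[x]$, the entries of $a_F$ and $b_F$ lie in the group algebra of the finitely generated subgroup
\[
\Lambda_F=\big\langle t_z^{-1}\gamma^\circ t_z: z\in F,\ \gamma\in K\cap G_z\big\rangle\subset G(x).
\]
For a compact set $K'$, let $e_{K'}(z)$ be the number of $\gamma\in K\cap G_z$ with $\gamma^\circ\notin K'$. Since $G(x)$ is abelian,
\[
\rank\Lambda_F\le\rk_{K'}(F)+\sum_{z\in F}e_{K'}(z).
\]
Lemmas~\ref{lem:tiles} and~\ref{lem:mrk} now show that, for almost every $x$,
\[
\limsup_n\frac{\rank\Lambda_{F_n(x)}}{|F_n(x)|}\le\mrk(G)+\EE_\infty e_{K'}(x).
\]
As $K'$ runs through an increasing sequence exhausting $G$, the bounded functions $e_{K'}$ decrease to $0$. So the left-hand side is at most $\mrk(G)<2\rho$ almost everywhere.

Thus, for almost every $x$ and all large $n$, the tile $F=F_n(x)$ satisfies $\dim\hat\Lambda_F=\rank\Lambda_F\le2\rho|F|$. Every character $\chi$ of $\Lambda_F$ extends to a character of $G(x)$. So by Lemma~\ref{lem:gap} we also have, for all large $n$,
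\[
\rank(a_F(\chi)+\eps)_++\rho|F|<\rank b_F(\chi)_+\qquad(\chi\in\hat\Lambda_F).
\]
Toms's theorem gives $(a_F+\eps)_+\precsim(b_F)_+$ in $M_{k|F|}(C(\hat\Lambda_F))$, and so $F$ is good by Lemma~\ref{lem:ineq}(b). Hence the measure of the union of the good tiles of $D_n$ tends to $1$ as $n\to\infty$, as required.
\end{proof}

For actions of amenable groups, comparison is automatic by \cite{GL}, and so we have the following.

\begin{cor}\label{cor:actions}
Let a countable amenable group $\Gamma$ act minimally and topologically freely on the Cantor set $X$, with abelian stabilisers. Then $\rc(C(X)\rtimes\Gamma)=\frac12\mrk(\Gamma\ltimes X)$. In particular, $C(X)\rtimes\Gamma$ is $\cZ$-stable if and only if $\mrk(\Gamma\ltimes X)=0$.
\end{cor}

In contrast with \cite[Theorem~5.4]{aHW}, the next corollary needs neither continuity of the isotropy nor a uniform bound on its rank.

\begin{cor}\label{cor:finite-rank}
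Let $G$ be as in Theorem~\ref{thm:formula}. Suppose that for each $\mu\in M(G)$, almost every isotropy subgroup has finite rank. Then $\dim_\nu c(C^*(G))\le1$.
\end{cor}

\begin{proof}
We have $\rk_K(E_n[x])\le\dim V(x)$ and $|E_n[x]|\to\infty$ almost everywhere. So $\mrk(G)=0$ by dominated convergence.
\end{proof}

The following construction is modelled on the algebras of \cite{Vil}. Embeddings of free abelian groups replace the coordinate projections, and finite quotients replace the point evaluations.

\begin{example}\label{ex:values}
Let $\beta\in[0,\infty]$. We construct a groupoid satisfying the hypotheses of Theorem~\ref{thm:formula} with $\mrk(G)=\beta$. Put $m_0=1$. Given $m_n$, let $d_n=\lfloor\beta m_n\rfloor$, or $d_n=nm_n$ if $\beta=\infty$, and put
\begin{gather*}
\Lambda_n=\ZZ^{d_n},\qquad Q_n=\Lambda_n/n!\Lambda_n,\qquad k_n=2^{n+1}|Q_n|,\\
Y_n=\{1,\dots,k_n\}\sqcup Q_n,\qquad m_{n+1}=m_n|Y_n|.
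\end{gather*}
Then $d_n/m_n\to\beta$ and $d_{n+1}\ge(k_n+1)d_n$. So there are embeddings $\iota_0,\dots,\iota_{k_n}$ of $\Lambda_n$ onto disjoint blocks of coordinates of $\Lambda_{n+1}$. Put $\iota_y=\iota_0$ for $y\in Q_n$. Let $\Lambda_n$ act on $Y_n$ by fixing $1,\dots,k_n$ and translating $Q_n$. The recursion
\[
g(y,z)=(gy,\iota_y(g)z)\qquad(g\in\Lambda_n,\ y\in Y_n,\ z\in X_{n+1})
\]
defines an action of $\Lambda_n$ on $X_n=\prod_{j\ge n}Y_j$ for every $n$.

Let $R_n$ be the full equivalence relation on the $m_n$-element set $Y_0\times\dots\times Y_{n-1}$. The groupoid $G_n=R_n\times(\Lambda_n\ltimes X_n)$ has unit space $X=X_0$. The recursion embeds it as an open subgroupoid of $G_{n+1}$, and we let $G=\bigcup_nG_n$. Then $G$ is Hausdorff, ample and amenable, with abelian isotropy. It contains the tail equivalence relation, and it preserves the product $\mu$ of the uniform measures. Hence $G$ is minimal, $M(G)=\{\mu\}$, and $G$ has comparison. If $x_j\in Q_j$ for all $j$, then any element of $\Lambda_n$ fixing $(x_n,x_{n+1},\dots)$ is divisible by $j!$ for all $j$. So such an $x$ has trivial isotropy, and $G$ is effective.

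Regard $R_l$ as an equivalence relation on $X$. Every compact $K$ lies in $G_l$ for all large $l$, and then $\rk_K(F)\le d_l$ for each $R_l$-class $F$. Thus $\mrk(G)\le\beta$.

For the reverse inequality, let $Z_n$ be the set of $x$ with $x_j\notin Q_j$ for all $j\ge n$. Then $\mu(Z_n)\to1$. Let $K\subset G_n$ be the compact set given by the standard basis of $\Lambda_n$ and the diagonal of $R_n$. For $x\in Z_n$ and $l>n$, the image of $K\cap G(x)$ in $\Lambda_l$ is a basis of the block $\iota_{x_{l-1}}\cdots\iota_{x_n}(\Lambda_n)$. Two points of $Z_n$ in the same orbit are $R_l$-equivalent for large $l$, and their blocks are disjoint unless they are $R_n$-equivalent. Hence $\rk_K(F)\ge d_n|F\cap Z_n|/m_n$ for every finite subset $F$ of an orbit. Thus $\mrk(G)\ge d_n\mu(Z_n)/m_n\to\beta$.

By Theorem~\ref{thm:formula}, $\rc(C^*(G))=\beta/2$.
\end{example}

\section{Application to actions of solvable groups}\label{sec:solvable}

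We now drop all hypotheses on the stabilisers, and use the structure of the acting group instead.

\begin{thm}\label{thm:normal}
Let a countable amenable group $\Gamma$ act minimally and topologically freely on the Cantor set $X$. Suppose that $\Gamma$ has an infinite normal subgroup $N$ such that the centraliser in $\Gamma$ of each finite subset of $N$ has no finite orbit in $X$. Then $C(X)\rtimes\Gamma$ is classifiable and has nuclear dimension at most $1$.
\end{thm}

In this section $G=\Gamma\ltimes X$, which has comparison by \cite{GL}. We regard $\Gamma$ as a group of full bisections. Then \eqref{eq:C} holds, and the closure of $\cB$ is $B=C(X)\rtimes N$. The proof has two steps. We first compare elements of $A$ up to an error in $B$ of small trace, and we then show that such errors are small in the Cuntz semigroup.

\begin{lemma}\label{lem:orbits}
An infinite normal subgroup $H$ of $\Gamma$ has no finite orbit in $X$.
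\end{lemma}

\begin{proof}
The set $\{x:|Hx|\le l\}$ is closed and $\Gamma$-invariant. It omits the points with trivial stabiliser, and so it is empty.
\end{proof}

For the first step we use a theorem of Szab\'o and Wouters \cite[Theorem~A]{SW}. Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$ factor, and let $\mathcal M\cong\mathcal M\mathbin{\bar\otimes}\mathcal R$ be a von Neumann algebra with separable predual. Then every action $\alpha$ of a countable amenable group on $\mathcal M$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal R}$.

\begin{lemma}\label{lem:step1}
Let $a,b\in M_k(\cA)$ be self-adjoint. Suppose that $m[(a+\eps)_+]\le m[b_+]$ for some $m\ge1$ and $\eps>0$. Then for every $\eta>0$ there is a partial comparison of $a$ with $b$ whose cost is less than $\eta$ at every trace.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:ineq}(b) and~\ref{lem:sos}, there are $\delta>0$ and $V,C_i\in M_k(\cA)\otimes M_m$ with
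\begin{equation}\label{eq:mcopies}
V^*(b\otimes1_m)V-a\otimes1_m=\delta+\sum_iC_i^*C_i .
\end{equation}
Fix $\tau\in T(A)$, and let $\mathcal M$ be the von Neumann algebra generated by $B$ in the GNS representation of $\tau|_B$. It is finite and injective. By Lemma~\ref{lem:orbits}, $B$ has no finite-dimensional representations, so $\mathcal M$ is of type $\mathrm{II}_1$. Hence $\mathcal M\cong\mathcal M\mathbin{\bar\otimes}\mathcal R$ by \cite{Connes}. Conjugation by the $u_g$ defines a trace-preserving action of $\Gamma$ on $\mathcal M$. By the theorem of Szab\'o and Wouters, $\mathcal M$ contains a sequence of unital systems of $m\times m$ matrix units that is asymptotically central and asymptotically $\Gamma$-invariant in the $2$-norm of $\tau$. By Kaplansky's density theorem, we can approximate these in $2$-norm by bounded sequences $e_{pq}=(e_{pq,n})_n$ in $\cB$.

Consider the $*$-algebra $\mathcal S$ of sequences of the form $\big(\sum_{g\in S}z_{g,n}u_g\big)_n$, where $S\subset\Gamma$ is finite and each $(z_{g,n})_n$ is a bounded sequence in $\cB$. The sequences that have such a form with $\|z_{g,n}\|_2\to0$ for all $g$ constitute a $*$-ideal $\mathcal N$ of $\mathcal S$. In $\mathcal S/\mathcal N$, the $e_{pq}$ form a unital system of matrix units commuting with $\cA$. So they define a unital $*$-homomorphism $M_k(\cA)\otimes M_m\to M_k(\mathcal S/\mathcal N)$.

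Apply this homomorphism to \eqref{eq:mcopies}. We obtain $v_n,c_{i,n}\in M_k(\cA)$, a finite set $S\subset\Gamma$, and $z_{g,n}\in M_k(\cB)$ with $\|z_{g,n}\|_2\to0$, such that
\[
v_n^*bv_n-a-\delta-\sum_ic_{i,n}^*c_{i,n}=\sum_{g\in S}z_{g,n}u_g.
\]
The left-hand side is self-adjoint. For any $z$, any unitary $u$ and any $t>0$, we have $zu+u^*z^*\ge-t-t^{-1}zz^*$. Taking $t=2\delta/|S|$ gives
\[
v_n^*bv_n+d_n-a\ge0,\quad\text{where}\quad d_n=\frac{|S|}{4\delta}\sum_{g\in S}z_{g,n}z_{g,n}^*\in M_k(\cB).
\]
So $(v_n,d_n,X)$ is a partial comparison, and its cost at $\tau$ tends to $0$. Now apply Theorem~\ref{thm:patch}.
\end{proof}

For the second step, we show that the blocks of an element of $\cB$ recur along orbits with any prescribed multiplicity.

\begin{lemma}\label{lem:step2}
Let $a\in M_k(\cB)$ be self-adjoint, let $\eps>0$, and let $W_0$ and $W_1$ be non-empty clopen sets. Suppose that $d_\tau((a+2\eps)_+)<\tau(1_{W_0})$ for all $\tau\in T(A)$. Then $(a-\eps)_+\precsim1_{W_0}\oplus1_{W_1}$.
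\end{lemma}

\begin{proof}
Put $b=1_{W_0}\otimes e_{11}\in M_k(\cB)$. We verify the hypothesis of Proposition~\ref{prop:good}. Fix $\mu$ and $\eta$, and take the tiles of Lemma~\ref{lem:tiles}. For almost every $x$ and all large $n$, Lemma~\ref{lem:gap} applies to $F=F_n(x)$ with $\rho=0$. The stabiliser $\Gamma_x$ is amenable, so $C^*(\Gamma_x)$ is nuclear, and $b_F$ is a non-zero projection with scalar entries, so it is full. By Lemmas~\ref{lem:stable} and~\ref{lem:ineq}(b), $F$ is good for $(a\otimes1_m,b\otimes1_m)$ for some $m$. Fix $n$ so large that the union $Y$ of the tiles with this property has measure greater than $1-\eta$.

For each such tile $F$ choose, in a Borel way, such an $m$, a base point $x\in F$, and $h_1,\dots,h_l\in\Gamma$ such that $h_1x,\dots,h_lx$ enumerates $F$. We require that $h_i\in Nh_j$ whenever $h_ix$ and $h_jx$ lie in the same $N$-orbit. Use the $h_i$ as the arrows $t_y$. The $(i,j)$ entries of $a_F$ and $b_F$ are then linear combinations of elements $h_i^{-1}gh_j$, where $g\in N$ and $gh_jx=h_ix$. Since $N$ is normal, these elements lie in $N\cap\Gamma_x$. So $a_F$ and $b_F$ are matrices over the group algebra of $N$.

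Partition the set of base points into countably many Borel sets $Z$ on each of which $m$, the $h_i$ and the matrices $a_F$ and $b_F$ are constant. Fix one such $Z$. Let $H$ be the centraliser in $\Gamma$ of the finitely many elements of $N$ that occur in these two matrices. The group $H$ preserves $\mu$ and has no finite orbit. So, by Poincar\'e recurrence, $Z\cap Hx$ is infinite for almost every $x\in Z$. Hence, after removing a null set, we can partition $Z$ in a Borel way into $m$-element sets $\{g_1x,\dots,g_mx\}$, where $x\in Z$, $g_1=1$ and $g_p\in H$.

Merge the $m$ tiles with these base points into one tile $F'$, and let $F$ be the tile of $x$. Use the arrows $h_ig_p$ from $x$ to the points of $F'$. No arrow in the support of $a$ joins two of the old tiles, and so
\[
a_{F'}=\bigoplus_{p=1}^mg_p^{-1}a_Fg_p=a_F\otimes1_m .
\]
Likewise $b_{F'}=b_F\otimes1_m$. Thus $F'$ is good for $(a,b)$. The merged tiles form a tiling of a conull subset of $Y$, as required.
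\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
We apply Lemma~\ref{lem:criterion} with $\rho=0$. Let $a$, $b$ and $\eps$ satisfy \eqref{eq:gap}, and let $W$ be a non-empty clopen set. Split $W$ into non-empty clopen sets $W_0$, $W_1$ and $W_2$. Since $A$ is simple, Lemma~\ref{lem:stable} gives $m$ with $m[(a+\eps)_+]\le m[b_+]$. By Lemma~\ref{lem:step1} and \eqref{eq:partial}, there is a positive $d\in M_k(\cB)$ such that
\[
(a-\eps)_+\precsim b_+\oplus(d-\eps/2)_+\oplus1_{W_2}
\]
and $8\tau(d)/\eps<\tau(1_{W_0})$ for all $\tau$. Then $d_\tau((d-\eps/8)_+)<\tau(1_{W_0})$ for all $\tau$. Lemma~\ref{lem:step2}, applied to $d-3\eps/8$ and $\eps/8$, gives $(d-\eps/2)_+\precsim1_{W_0}\oplus1_{W_1}$. Hence $(a-\eps)_+\precsim b_+\oplus1_W$. So $\rc(A)=0$, and the theorem follows from \eqref{eq:TW}.
\end{proof}

Recall that an \emph{FC-group} is a group whose conjugacy classes are all finite.

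\begin{cor}\label{cor:solvable}
Let $\Gamma$ be a countably infinite amenable group that satisfies one of the following conditions:
\begin{enumerate}
\item $\Gamma$ is virtually solvable;
\item $\Gamma$ has an infinite normal subgroup which is an FC-group;
\item $\Gamma$ has two commuting infinite normal subgroups;
\item $\Gamma=H\wr\Lambda$, where $H$ is non-trivial and $\Lambda$ is infinite.
\end{enumerate}
Then for every minimal and topologically free action of $\Gamma$ on the Cantor set $X$, the crossed product $C(X)\rtimes\Gamma$ is classifiable.
\end{cor}

\begin{proof}
In each case we exhibit a subgroup $N$ as in Theorem~\ref{thm:normal}, using Lemma~\ref{lem:orbits} throughout.

In case (b), let $N$ be the given subgroup. The centraliser of a finite subset of $N$ contains a subgroup of finite index in $N$, and so has no finite orbit.

In case (a), choose a solvable normal subgroup of finite index, and let $N$ be the last infinite term of its derived series. Then $N$ is normal in $\Gamma$ and has finite commutator subgroup. So $N$ is an FC-group, and we are in case (b).

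In case (c), let $N$ be one of the two subgroups. Its centraliser contains the other.

In case (d), let $N=\bigoplus_\Lambda H$. The centraliser of a finite subset of $N$ contains $\bigoplus_{\Lambda\setminus I}H$ for some finite $I\subset\Lambda$. Suppose that this last group has an orbit with at most $l$ points. Every finite $J\subset\Lambda$ is disjoint from some translate of $I$. So the closed set of points whose orbit under $\bigoplus_JH$ has at most $l$ points is non-empty. These sets decrease as $J$ grows. By compactness, $N$ has an orbit with at most $l$ points, which contradicts Lemma~\ref{lem:orbits}.
\end{proof}

\end{document}
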